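\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Util}{\mathrm{Util}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\Tags}{\mathcal{T}}

\title{On the Inefficiency of Adaptive Item Prices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Walrasian market is run by one price per item. When goods are free of complements, that is, when valuations are subadditive, exact Walrasian prices need not exist. It has been open whether item prices can still guarantee a constant fraction of the optimal welfare from price-taking buyers whose valuations are drawn independently from known distributions. Simultaneous auctions give such a guarantee in equilibrium, and so do adaptive prices on bundles.

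We show that item prices do not, even if the seller posts new, personalized and randomized prices for every buyer and learns the entire valuation of each buyer who has left. There are markets with $n$ identically distributed subadditive buyers in which every such policy loses a factor
$\Omega(\log\log\log n/\log\log\log\log n)$.
This is nearly the exact rate: item prices can always achieve a factor $O(\log\log\log n)$, whatever the number of items.

The impossibility extends to entry fees. It even extends to menus of $2^{o(m)}$ two-part tariffs on $m$ items, whereas menus of $2^m$ tariffs are known to give a constant.
\end{abstract}

\section{Introduction}

The appeal of a price system is that it asks very little of the market. Each good carries one number, each buyer takes the bundle she likes best, and the result is supposed to be efficient. For indivisible goods this promise is kept under gross substitutes \cite{KC}, and essentially no further \cite{GS}. Beyond that class, or when information is private, one can only hope for a fixed fraction of the optimal welfare.

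Babaioff, Lucier, Nisan and Paes Leme \cite{BLNP} asked for such guarantees in markets of every size. They studied buyers who manipulate the Walrasian mechanism, and proved that under bounded overbidding the manipulation costs only a constant factor, for valuations as general as the fractionally subadditive (XOS) ones. With additive bids, the Dutch version of their mechanism is the simultaneous first-price auction. Its equilibria achieve half of the optimal welfare for all independent subadditive buyers \cite{FFGL}. Thus strategic bidding on items is approximately efficient throughout the complement-free world.

The corresponding question for \emph{price-taking} buyers has proved harder. A seller who knows the distributions of the valuations posts item prices, and the buyers arrive in turn and buy what they demand. Feldman, Gravin and Lucier \cite{FGL} obtained a factor $2$ for XOS buyers and $O(\log m)$ for subadditive buyers, where $m$ is the number of items. The latter was improved to $O(\log m/\log\log m)$ by Zhang \cite{Zhang} and to $O(\log\log m)$ by D\"utting, Kesselheim and Lucier \cite{DKL}, who conjectured that item prices achieve a constant.

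Correa and Cristi \cite{CC} then found an online allocation rule with a constant factor. It has since been made efficient \cite{MNP} and improved to a factor $4$ \cite{KMRS}. These guarantees can be obtained with personalized, adaptive prices on \emph{bundles}. Whether item pricing can also achieve a constant is recorded as open in both \cite{MNP} and \cite{KMRS}.

\paragraph{Our results}
We answer this question in the negative, for the most permissive form of sequential item pricing. The seller may change every price before every arrival, withhold any items, randomize, and see the full valuations of all earlier buyers. Even so, there are markets with $n$ independent and identically distributed subadditive buyers in which he loses a factor
\[
\Omega\left(\frac{\log\log\log n}{\log\log\log\log n}\right).
\]
Because the buyers are identically distributed, it does not help him to choose their order. An adaptive seller who prices bundles loses only a factor $4$, so the loss is caused by the additivity of the prices.

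The result survives a large amount of nonlinearity. Suppose each buyer chooses from a menu of tariffs, each consisting of an entry fee and a vector of item prices. Bundle pricing is a menu of $2^m$ tariffs. We show that menus of size $2^{o(m)}$ cannot guarantee a constant.

Finally, we show that the dependence on $n$ is nearly right. In every market with $n$ independent subadditive buyers, some item pricing loses only a factor $O(\log\log\log n)$. This bound does not depend on the number of items, and the pricing is not adaptive.

\paragraph{Other related work}
The earlier impossibility results that we know of for this problem are constants slightly above $2$, and they hold for all online algorithms \cite{CZ,KMRS}. The $\Omega(\log\log m)$ example of \cite{DKL} limits the proof technique of that paper and not item prices themselves. Constant factors are known for identical items \cite{EFRS}, and for XOS buyers even when the seller has few samples \cite{RS}. On the strategic side, \cite{BLNP} has been continued for large markets \cite{CT} and for approximate welfare maximizers \cite{DKT}.

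We borrow several tools. Valuations defined by minimum covers appear in \cite{BR,DKL,CZ,KMRS}. Adding a constant to make a monotone function subadditive is a standard device; see \cite{DNS}. We need digraphs with no short cycles in which every small set of vertices has a common in-neighbor. Their existence is due to Anbalagan et al.\ \cite{AHL}. We give a short direct construction, for which we claim no priority. We also use low-degree influences \cite{OD} and the energy increment behind strong regularity \cite{AFKS}. The upper bound uses the revenue and utility accounting of \cite{FGL}, the doubly exponential scales of \cite{DKL}, binary search on item prices as in \cite{AKS}, and Feige's rounding theorem \cite{Feige}.

\section{Preliminaries}

\paragraph{Notation}
We write $[n]=\{1,\dots,n\}$ and $y^+=\max\{y,0\}$. The indicator function of a set $S$ is $\one_S$. For a price vector $p$ we write $p(S)=\sum_{j\in S}p_j$. The symbol $\log$ is the logarithm in base $2$.

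\paragraph{Valuation functions}
There is a set $U$ of $m$ items. A valuation is a monotone function $v:2^U\to\R_+$ with $v(\emptyset)=0$. It is \emph{subadditive} if $v(S\cup T)\le v(S)+v(T)$ for all $S,T$. A bundle is \emph{demanded} at prices $p$ if it maximizes $v(S)-p(S)$.

\paragraph{Market economy}
There are $n$ buyers. Their valuations $v_1,\dots,v_n$ are subadditive and are drawn independently from known distributions. The welfare of an allocation $(S_1,\dots,S_n)$ is $\sum_i v_i(S_i)$. We write $\OPT$ for the expected maximum welfare, and assume that it is finite.

\paragraph{Item pricing}
The buyers arrive in the order $1,\dots,n$. Before buyer $t$ arrives, the seller chooses $p^t\in[0,\infty]^U$, with price $\infty$ on the items already sold. The choice may depend on $t$, on the valuations and purchases of all earlier buyers, and on random coins. Buyer $t$ then buys a bundle demanded at $p^t$. We call any such policy an \emph{item pricing}.

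Ties are broken by any rule, possibly randomized, that does not look at the valuations of later buyers. Our results hold for every such rule. In particular, the lower bounds hold if the seller breaks the ties.

\paragraph{Menus of tariffs}
A \emph{tariff} is an entry fee together with a vector of item prices. In a \emph{menu pricing of size $Q$} the seller, with the same information as above, offers each buyer at most $Q$ tariffs. Walking away counts as one of them, with no fee and infinite prices. The buyer selects a tariff and buys a bundle demanded at its prices. Fees are transfers and do not enter the welfare.

\section{What Item Prices Can Do}

We first describe three things that the seller can do. The first two give our upper bound, and a hard market has to defeat all three. For a price vector $p$ and $T\subseteq U$, let
\[
\Util(p,T)=\sum_i\E\Big[\max_{S\subseteq U\setminus T}\big(v_i(S)-p(S)\big)\Big].
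\]
The following accounting is standard \cite{FGL,DKL}.

\begin{lemma}[Fixed prices]\label{lem:fixed}
Offering the unsold items to every buyer at the same prices $p\in\R_+^U$ gives expected welfare at least $\min_T\big(p(T)+\Util(p,T)\big)$.
\end{lemma}

\begin{proof}
Let $T$ be the set of items eventually sold. The set sold before buyer $i$ arrives is independent of $v_i$ and is contained in $T$. So the buyers' total expected utility is at least $\E[\Util(p,T)]$. The revenue is $p(T)$, and welfare is utility plus revenue.
\end{proof}

A \emph{rationing} fixes disjoint bundles $S_1,\dots,S_n$ in advance. It offers $S_i$ to buyer $i$ at price zero, and all other items at price $\infty$. Its expected welfare is $\sum_i\E[v_i(S_i)]$.

\begin{lemma}[Rationing]\label{lem:ration}
Let $W$ be a random bundle, independent of the valuations, with $\Pr[j\in W]\le 1/n$ for every item $j$. Then some rationing has expected welfare at least $\frac12\sum_i\E[v_i(W)]$.
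\end{lemma}

\begin{proof}
Feige \cite{Feige} proved the following. If $\bar v_1,\dots,\bar v_n$ are subadditive valuations and $W_1,\dots,W_n$ are random bundles with $\sum_i\Pr[j\in W_i]\le1$ for all $j$, then some allocation has welfare at least $\frac12\sum_i\E[\bar v_i(W_i)]$. Apply this with $\bar v_i(S)=\E[v_i(S)]$ and $W_i=W$.
\end{proof}

Giving all items to the buyer with the largest expected value for them loses at most a factor $n$. So no family of markets with a bounded number of buyers can rule out a constant.

\begin{example}[Mirroring]\label{ex:mirror}
Suppose that the first buyer is additive, with random item values $w_j$ that have no atoms and sum to at most $\epsilon$. The second buyer has a fixed subadditive valuation $v$ with $v(U)=1$. The seller posts an independent copy $w'$ of $w$. The sold set $\{j:w_j>w'_j\}$ and its complement have the same distribution. By subadditivity the unsold set has expected value at least $1/2$, so the expected welfare is at least $1/2-\epsilon$.
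\end{example}

This symmetry drives the constants of \cite{FFGL,CC}. In our hard market the buyers react to the prices in a way that the seller cannot imitate.

\section{Bounding the Inefficiency of Item Prices}

We state all the results first and prove them in the subsections. The main theorem is the following.

\begin{theorem}\label{thm:main}
For every integer $k\ge2$ there is $n_k$, with $\log\log\log n_k=O(k\log k)$, such that the following holds for all $n\ge n_k$. There is a market with $n$ independent buyers, all drawn from the same finitely supported distribution over subadditive valuations, in which every item pricing has expected welfare at most $8\,\OPT/k$.
\end{theorem}

The next theorem extends this to menus of tariffs.

\begin{theorem}\label{thm:menu}
For all $k\ge 2$ and $n\ge n_k$ there is $c>0$ with the following property. For arbitrarily large $m$, there is a market with $m$ items and $n$ independent, identically distributed subadditive buyers in which every menu pricing of size at most $2^{cm}$ has expected welfare at most $10\,\OPT/k$.
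\end{theorem}

In the other direction, the two policies of the previous section are enough to nearly match Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:upper}
Let $K=\lceil\log(2+\log\log(10n))\rceil$. In every market with $n$ independent subadditive buyers, some fixed price vector or some rationing has expected welfare at least $\OPT/(21K)$.
\end{theorem}

\begin{corollary}
Over markets with $n$ independent subadditive buyers, the worst ratio between $\OPT$ and the expected welfare of the best item pricing is
\[
\Omega\left(\frac{\log\log\log n}{\log\log\log\log n}\right)
\qquad\text{and}\qquad O(\log\log\log n).
\]
\end{corollary}

Here is the plan for Theorem~\ref{thm:main}. Almost every buyer is \emph{small} and has negligible value. A rare \emph{large} buyer accounts for almost all of $\OPT$. We call a bundle \emph{thin}, roughly, if the large buyer could afford it at a typical moment in a run of some item pricing against small buyers. Her value for a bundle is the number of thin bundles needed to cover it, capped at $k$. She then typically gets value at most $1$, and the task is to show that $k$ thin bundles, coming from $k$ unrelated runs, cannot cover $U$.

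The items are the points of a product space, and each small buyer buys along one coordinate. Her valuation leads her to a coordinate that comes ``after'' all the coordinates on which the current prices noticeably depend. This lets us merge any $k$ runs into one causal order, and it breaks the symmetry of Example~\ref{ex:mirror}. Next, an item on offer at a typical moment was also on offer at many causally earlier moments. We change one coordinate of the item so that it falls into one of those earlier purchases. If the $k$ bundles covered $U$, we could repeat this step until we reached items that were sold more often than is possible.

\subsection{The items}

Fix $k\ge2$ and put
\[
L=(4k^2+1)^k,\qquad x_1=(20k^2L)^2,\qquad x_{\lambda+1}=x_\lambda^{16},\qquad n_k=x_{L+1}.
\]
Then $\log\log n_k=O(L)$, so $\log\log\log n_k=O(k\log k)$. Fix $n\ge n_k$. For each \emph{level} $\lambda\in[L]$ let $q_\lambda=1/(nx_\lambda^2)$, and let $\beta=2/(nx_1)$. We have
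\begin{equation}\label{eq:q}
q_\lambda\ge n^{-2},\qquad \sum_{\lambda\in[L]} q_\lambda\le\frac1{2kn},\qquad \sum_{\lambda\in[L]} x_\lambda q_\lambda\le\beta .
\end{equation}
The remaining parameters, each defined from the earlier ones, are
\begin{gather*}
\delta=n^{-9k},\qquad Z=knL\delta^{-2},\qquad M_\kappa=(2nL)^\kappa\quad(\kappa\ge1),\qquad M=M_{Z+1}+1,\\
r=3LM^2\delta^{-2},\qquad d=kn,\qquad N=kn(dr^d+n).
\end{gather*}

\paragraph{Tags}
A \emph{tag} is a sequence $b=(S_0,\dots,S_d)$ of subsets of $[N]$ such that $|S_j|\le r^j$ for all $j$, and $S_0=\{\alpha\}$ for some $\alpha\notin S_1\cup\dots\cup S_d$. We call $\alpha$ the \emph{label} of $b$. A tag $b$ \emph{remembers} a tag $c$ if $S_{j-1}(c)\subseteq S_j(b)$ for all $j\in[d]$. Let $\Tags$ be the set of all tags.

A label $\alpha$ is \emph{fresh} for a set $I$ of tags if no tag in $I$ has label $\alpha$, and some tag with label $\alpha$ remembers every tag in $I$.

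\begin{lemma}\label{lem:tags}
\leavevmode
\begin{enumerate}
\item[(a)] Any set of at most $d$ tags can be linearly ordered so that, within the set, each tag remembers only tags strictly before it. In particular, no tag remembers itself.
\item[(b)] If $|I|\le r$, then all but at most $dr^d$ labels are fresh for $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that $1\le j\le d$ and that each of $b_0,\dots,b_{j-1}$ remembers the next tag in the sequence $b_0,\dots,b_j$. Then $S_0(b_j)\subseteq S_1(b_{j-1})\subseteq\dots\subseteq S_j(b_0)$, so $b_j\ne b_0$. Hence the relation has no cycle of length at most $d$.

(b) For $j\in[d]$ let $S_j=\bigcup_{c\in I}S_{j-1}(c)$, so that $|S_j|\le r^j$. If $\alpha$ lies in none of these sets, then $(\{\alpha\},S_1,\dots,S_d)$ is a tag that remembers all of $I$. Moreover $S_1$ contains the label of every tag in $I$.
\end{proof}

The set of items is
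\[
U=\{0,1,\dots,L\}^{\Tags}.
\]
Let $\mu$ be the product probability measure on $U$ under which each coordinate equals $\lambda\in[L]$ with probability $q_\lambda$, and is $0$ otherwise. Write $H_{b,\lambda}=\{\omega\in U:\omega_b=\lambda\}$. Norms and expectations of functions on $U$ refer to $\mu$. For $I\subseteq\Tags$, let $\E_If$ be the conditional expectation of $f$ given the coordinates in $I$.

\paragraph{Influential tags}
Every $f:U\to[0,1]$ has an orthogonal decomposition $f=\sum_{J\subseteq\Tags}f^{=J}$ with $\E_If=\sum_{J\subseteq I}f^{=J}$ for all $I$ \cite[Section 8.3]{OD}. Define
\[
\Inf(f)=\Big\{b\in\Tags:\sum_{J\ni b,\ |J|\le M}\|f^{=J}\|_2^2>\delta^2/M\Big\}.
\]
Summed over all $b$, the inner sums are at most $M\|f\|_2^2\le M$. Hence $|\Inf(f)|\le M^2\delta^{-2}$. Orthogonality also gives
\begin{equation}\label{eq:drop}
\|\E_If-\E_{I'}f\|_2\le\delta
\qquad\text{if } I'\subseteq I,\ |I|\le M\text{ and }(I\setminus I')\cap\Inf(f)=\emptyset .
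\end{equation}

For $\kappa\in[Z]$, a \emph{$\kappa$-core} of $f$ is a set $I\subseteq\Inf(f)$ with $|I|\le M_\kappa$ such that
\[
\|\E_{I'}f-\E_If\|_2\le2\delta\qquad\text{for all }I'\supseteq I\text{ with }|I'|\le M_{\kappa+1}.
\]

\begin{lemma}\label{lem:core}
Every $f:U\to[0,1]$ has a $\kappa$-core for all but at most $\delta^{-2}$ values of $\kappa\in[Z]$.
\end{lemma}

\begin{proof}
Let $a_\kappa$ be the maximum of $\|\E_If\|_2^2$ over $I\subseteq\Inf(f)$ with $|I|\le M_\kappa$. This sequence is nondecreasing and lies in $[0,1]$. So $a_{\kappa+1}-a_\kappa\le\delta^2$ with at most $\delta^{-2}$ exceptions. For such a $\kappa$ let $I$ attain $a_\kappa$. Given $I'\supseteq I$ with $|I'|\le M_{\kappa+1}$, let $I''=I'\cap\Inf(f)$. Then
\[
\|\E_{I''}f-\E_If\|_2^2=\|\E_{I''}f\|_2^2-\|\E_If\|_2^2\le\delta^2,
\]
and $\|\E_{I'}f-\E_{I''}f\|_2\le\delta$ by \eqref{eq:drop}.
\end{proof}

\subsection{Typical offers do not cover the market}

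This subsection is the combinatorial part of the proof, and it involves no valuations.

Consider distinct tags $b_1,\dots,b_n$ and sets $A_{s,\lambda}\subseteq U$ for $s\in[n]$ and $\lambda\in[L]$. One should think of $A_{s,\lambda}$ as the region in which a noticeable share of the items is on offer at step $s$ at price level at most $\lambda$. A step $s$ \emph{hits} an item $\omega$ if $\omega\in A_{s,\lambda}\cap H_{b_s,\lambda}$ for some $\lambda$. An item is \emph{overloaded} if more than $4k$ steps hit it. We call these data a \emph{record} if
\begin{enumerate}
\item[(R1)] membership in $A_{s,\lambda}$ depends only on the coordinates remembered by $b_s$, and
\item[(R2)] the overloaded items have measure at most $n^{-15k}$.
\end{enumerate}

In a record, let $\prec$ be the transitive closure of the relation that puts $s$ below $t$ whenever $b_t$ remembers $b_s$. By Lemma~\ref{lem:tags}(a), this is a strict partial order on $[n]$. A step $s$ is a \emph{substitute} for $(t,\lambda,\omega)$ if
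\[
s\prec t,\qquad \omega\in A_{s,\lambda},\qquad\text{and}\qquad
u\prec s\ \text{ for every }u\prec t\text{ with }\omega_{b_u}\ne0 .
\]
A substitute $s$ has $\omega_{b_s}=0$, since otherwise $s\prec s$. Let $F_{t,\lambda}$ be the set of $\omega\in A_{t,\lambda}$ for which $(t,\lambda,\omega)$ has fewer than $n/x_\lambda$ substitutes. A step $t$ is \emph{typical} if $\mu(F_{t,\lambda})\le x_\lambda^{-1/2}$ for every $\lambda\in[L]$.

\begin{lemma}\label{lem:typical}
In every record, all but at most $n/k$ steps are typical.
\end{lemma}

\begin{proof}
Fix $\lambda$ and let $O(\omega)=\{s:\omega\in A_{s,\lambda}\}$. We first show that $O(\omega)$ rarely contains a large antichain.

Let $J$ be an antichain of $4k+1$ steps. By (R1), the event $J\subseteq O(\omega)$ is independent of the coordinates $b_s$ with $s\in J$. If this event holds and all those coordinates equal $\lambda$, then $\omega$ is overloaded. So the event has measure at most $n^{-15k}q_\lambda^{-(4k+1)}$. By \eqref{eq:q} and a union bound over $J$, the items $\omega$ for which $O(\omega)$ contains an antichain of size $4k+1$ have measure at most $n^{-15k+3(4k+1)}\le1/n$.

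Take any other $\omega$. By Dilworth's theorem \cite{Dil}, $O(\omega)$ can be partitioned into at most $4k$ chains. Let $\nu(\omega)$ be the number of steps $u$ with $\omega_{b_u}\ne0$. As $t$ moves up a chain, the set $\{u\prec t:\omega_{b_u}\ne0\}$ only grows. So the chain splits into at most $\nu(\omega)+1$ groups on which this set is constant. Within a group, every step below $t$ is a substitute for $(t,\lambda,\omega)$. Therefore $\omega\in F_{t,\lambda}$ for at most $4k(\nu(\omega)+1)\lceil n/x_\lambda\rceil$ steps $t$.

Since $\E\,\nu\le1$ and $n\ge x_\lambda$, we get
\[
\sum_t\mu(F_{t,\lambda})\le \frac{16kn}{x_\lambda}+1\le\frac{17kn}{x_\lambda}.
\]
So at most $17kn/\sqrt{x_\lambda}\le n/(kL)$ steps violate the condition at level $\lambda$. Now sum over $\lambda$.
\end{proof}

The next lemma will bound the length of a walk through the items.

\begin{lemma}\label{lem:sequence}
Let $y_1,\dots,y_\ell$ be distinct elements of a linear order, colored with at most $k$ colors so that each color class is an increasing subsequence. For $i\le j$, call position $i$ \emph{live at $j$} if $y_i=\min\{y_i,\dots,y_j\}$. If at most $h$ positions are live at each $j$, then $\ell<(h+1)^k$.
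\end{lemma}

\begin{proof}
We use induction on the number of colors. With no colors the sequence is empty. Otherwise, cut the sequence after each position that is live at $\ell$. This gives at most $h$ blocks, each ending with its minimum. The other entries of a block are larger than its last entry, so they do not share its color. They form a consecutive subsequence that satisfies the hypothesis with $k-1$ colors. Hence each block has length at most $(h+1)^{k-1}$, and $\ell\le h(h+1)^{k-1}$.
\end{proof}

\begin{lemma}\label{lem:walk}
Take any $k$ records $(b^i_s,A^i_{s,\lambda})$, $i\in[k]$, and a typical step $t_i$ in each. Then for some $\lambda\in[L]$,
\[
\mu\Big(U\setminus\bigcup_{i=1}^kA^i_{t_i,\lambda}\Big)>x_\lambda^{-1/2}.
\]
\end{lemma}

\begin{proof}
Suppose not. Let $B$ be the set of all the tags $b^i_s$; different records may share tags. Since $|B|\le d$, we can order $B$ as in Lemma~\ref{lem:tags}(a). If $s\prec t$ in record $i$, then $b^i_s<b^i_t$ in this order.

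Call an item \emph{$\lambda$-good} if it lies in some $A^i_{t_i,\lambda}$, lies in no $F^i_{t_i,\lambda}$, and is overloaded in none of the records. The other items have measure at most
\begin{equation}\label{eq:bad}
x_\lambda^{-1/2}+kx_\lambda^{-1/2}+kn^{-15k}\le(k+2)x_\lambda^{-1/2}\le\tfrac12x_\lambda^{-1/4}.
\end{equation}

\emph{Building a walk.} We construct sets $\Omega_0,\dots,\Omega_L\subseteq U$ such that $\mu(\Omega_\lambda)\ge x_{\lambda+1}^{-1/4}$, and every $\omega\in\Omega_\lambda$ has $\omega_b\le\lambda$ for all $b\in B$. Let $\Omega_0$ consist of the items that vanish on $B$. By \eqref{eq:q}, $\mu(\Omega_0)\ge1/2$.

Given $\Omega_{\lambda-1}$, consider a $\lambda$-good $\omega\in\Omega_{\lambda-1}$ and fix one $i$ with $\omega\in A^i_{t_i,\lambda}$. In record $i$, the triple $(t_i,\lambda,\omega)$ has at least $n/x_\lambda$ substitutes. For each substitute $s$, form a \emph{child} of $\omega$ by changing coordinate $b^i_s$ from $0$ to $\lambda$. Let $\Omega_\lambda$ be the set of all children of all such $\omega$.

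A child has exactly one coordinate in $B$ with value $\lambda$, so it determines its parent. Its measure is at least $q_\lambda$ times that of its parent. By \eqref{eq:bad},
\[
\mu(\Omega_\lambda)\ge\tfrac12x_\lambda^{-1/4}\cdot\frac n{x_\lambda}\cdot q_\lambda
=\tfrac12x_\lambda^{-13/4}\ge x_\lambda^{-4}=x_{\lambda+1}^{-1/4}.
\]

In particular $\mu(\Omega_L)>kn^{-15k}$, so some $\omega^L\in\Omega_L$ is overloaded in no record. Let $\omega^0,\dots,\omega^L$ be its line of descent. None of these items is overloaded. Suppose that the move from $\omega^{\lambda-1}$ to $\omega^\lambda$ used record $i_\lambda$ and substitute $s_\lambda$, and let $c_\lambda$ be the coordinate that it changed. The tags $c_1,\dots,c_L$ are distinct. Give $c_\lambda$ the color $i_\lambda$.

\emph{Each color class increases.} Let $\lambda<\lambda'$ and $i_\lambda=i_{\lambda'}=i$. We have $s_\lambda\prec t_i$, and coordinate $c_\lambda$ of $\omega^{\lambda'-1}$ is nonzero. Since $s_{\lambda'}$ is a substitute, $s_\lambda\prec s_{\lambda'}$. Thus $c_\lambda<c_{\lambda'}$.

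\emph{Few positions are live.} Suppose that position $\lambda$ is live at $j$ in the sequence $c_1,\dots,c_L$. The items $\omega^{\lambda-1}$ and $\omega^j$ differ only in the coordinates $c_\lambda,\dots,c_j$. None of these comes before $c_\lambda$, so $c_\lambda$ remembers none of them. We have $\omega^{\lambda-1}\in A^{i_\lambda}_{s_\lambda,\lambda}$, and by (R1) the same holds for $\omega^j$. Also, coordinate $c_\lambda$ of $\omega^j$ equals $\lambda$. So step $s_\lambda$ of record $i_\lambda$ hits $\omega^j$. Since $\omega^j$ is overloaded in no record, at most $4k^2$ positions are live at $j$.

Lemma~\ref{lem:sequence} now gives $L<(4k^2+1)^k$, contrary to the definition of $L$.
\end{proof}

\subsection{The buyers}

\paragraph{Small buyers}
A \emph{report} is a tuple $(b,C_1,\dots,C_L)$, where $C_\lambda\subseteq U$ and $b$ is a tag that remembers every tag in $\bigcup_\lambda\Inf(\one_{C_\lambda})$. Its \emph{label} is the label of $b$. Its \emph{bundle} and its \emph{worth} are
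\[
R=\bigcup_{\lambda}(C_\lambda\cap H_{b,\lambda}),\qquad
\sum_\lambda x_\lambda\,\mu(C_\lambda\cap H_{b,\lambda}).
\]
The worth is at most $\beta$ by \eqref{eq:q}. Reports are only a device for defining valuations; buyers send no messages.

For $\alpha\in[N]$, let $u_\alpha(\emptyset)=0$. For $X\neq\emptyset$, let $u_\alpha(X)$ be $\beta$ plus the largest worth of a report with label $\alpha$ whose bundle is contained in $X$. Such a report exists, since all the $C_\lambda$ may be empty. The function $u_\alpha$ is monotone, and it takes values in $[\beta,2\beta]$ on nonempty sets. Hence it is subadditive.

A report \emph{dominates} a set $S\subseteq U$ if
\begin{equation}\label{eq:dom}
\big\|\big(\E_I(\one_S-\one_{C_\lambda})\big)^+\big\|_1\le\frac{3k}{x_\lambda}
\qquad\text{for all }\lambda\in[L]\text{ and all }I\subseteq\Tags\text{ with }|I|<M .
\end{equation}
The next lemma says that the purchase of a small buyer describes everything a large buyer could have afforded. Her private label is what stops the seller from steering her toward a convenient tag.

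\begin{lemma}\label{lem:small}
Fix $p\in[0,\infty]^U$. For all but at most $dr^d$ labels $\alpha$, every bundle $X$ demanded by $u_\alpha$ at $p$ contains the bundle of a report with label $\alpha$ that dominates all sets $S$ with $p(S)\le k$.
\end{lemma}

\begin{proof}
Let $P(\omega)=p_\omega/\mu(\omega)$, so that $p(S)$ is the integral of $P$ over $S$. For $\lambda\in[L]$ put
\[
C^*_\lambda=\{P\le x_\lambda\},\qquad Y_\lambda=\{P\le x_\lambda/2\},\qquad e_\lambda=(1-P/x_\lambda)^+ .
\]
Let $I^*$ be the union of the sets $\Inf(\one_{C^*_\lambda})$, $\Inf(\one_{Y_\lambda})$ and $\Inf(e_\lambda)$ over all $\lambda$. Then $|I^*|\le r$. By Lemma~\ref{lem:tags}(b), it suffices to treat a label $\alpha$ that is fresh for $I^*$.

\emph{All tags with label $\alpha$ are almost equally profitable.} The \emph{profit} of a report is its worth minus the price of its bundle. A report with tag $b$ has profit at most
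\[
\Pi(b)=\sum_\lambda x_\lambda\,\E[e_\lambda\one_{H_{b,\lambda}}].
\]
If $b$ has label $\alpha$, then $b\notin I^*$. So \eqref{eq:drop}, with $I=\{b\}$ and $I'=\emptyset$, gives $|\E[e_\lambda\one_{H_{b,\lambda}}]-q_\lambda\E e_\lambda|\le\delta$. Thus $\Pi$ varies by at most $2Lx_L\delta$ among the tags with label $\alpha$.

\emph{The buyer misses few cheap items.} Let $b^*$ have label $\alpha$ and remember all of $I^*$. Then $(b^*,C^*_1,\dots,C^*_L)$ is a report with profit exactly $\Pi(b^*)$. We claim that $X$ contains the bundle of a report $(b,C_1,\dots,C_L)$ with label $\alpha$ and profit at least $\Pi(b^*)$. If the starred report has an empty bundle, it is such a report. Otherwise, buying its bundle gives utility at least $\beta+\Pi(b^*)>0$. Then $X\ne\emptyset$, and the report attaining $u_\alpha(X)$ has the required profit.

Each item $\omega\in(Y_\lambda\setminus C_\lambda)\cap H_{b,\lambda}$ lowers the profit, relative to $\Pi(b)$, by at least $\mu(\omega)x_\lambda/2$. Therefore
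\begin{equation}\label{eq:miss}
\mu\big((Y_\lambda\setminus C_\lambda)\cap H_{b,\lambda}\big)\le 4Lx_L\delta/x_\lambda\le n\delta .
\end{equation}

\emph{The set $H_{b,\lambda}$ is a faithful sample.} Let $h=\one_{Y_\lambda}-\one_{C_\lambda}$. The tag $b$ is not in $\Inf(\one_{Y_\lambda})$, because $\alpha$ is fresh. It is not in $\Inf(\one_{C_\lambda})$, because it does not remember itself. Given $I$ with $|I|<M$, let $I_0=I\setminus\{b\}$ and $I_1=I\cup\{b\}$. By \eqref{eq:drop}, $\|\E_{I_1}h-\E_{I_0}h\|_2\le2\delta$. The function $\E_{I_0}h$ is independent of coordinate $b$. Using Jensen's inequality and then \eqref{eq:miss},
\[
q_\lambda\|(\E_{I_0}h)^+\|_1
\le\E\big[(\E_{I_1}h)^+\one_{H_{b,\lambda}}\big]+2\delta
\le\E\big[h^+\one_{H_{b,\lambda}}\big]+2\delta\le(n+2)\delta .
\]
Since $I$ is one of $I_0$ and $I_1$, we get $\|(\E_Ih)^+\|_1\le n^2(n+2)\delta+2\delta\le1/n$.

Finally, $p(S)\le k$ implies $\mu(S\setminus Y_\lambda)\le2k/x_\lambda$. As $\one_S-\one_{C_\lambda}\le\one_{S\setminus Y_\lambda}+h$, this gives \eqref{eq:dom}.
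\end{proof}

\paragraph{Large buyers}
For $\kappa\in[Z]$, a \emph{$\kappa$-history} consists of $n$ reports $(b_s,C_{s,1},\dots,C_{s,L})$, with distinct tags and pairwise disjoint bundles, together with a $\kappa$-core $I_{s,\lambda}$ of each $\one_{C_{s,\lambda}}$. Given a $\kappa$-history, put
\[
g_{s,\lambda}=\E_{I_{s,\lambda}}\one_{C_{s,\lambda}},\qquad
A_{s,\lambda}=\{g_{s,\lambda}\ge1/(2k)\}.
\]

\begin{lemma}\label{lem:record}
The tags $b_s$ and the sets $A_{s,\lambda}$ of a $\kappa$-history form a record.
\end{lemma}

\begin{proof}
Property (R1) holds because $I_{s,\lambda}\subseteq\Inf(\one_{C_{s,\lambda}})$. For (R2), let $I$ consist of all the tags $b_s$ and all the cores. Then $|I|\le n+nLM_\kappa\le M_{\kappa+1}$. The sets $C_{s,\lambda}\cap H_{b_s,\lambda}$ are pairwise disjoint. Taking conditional expectations gives
\[
\sum_{s,\lambda}\one_{H_{b_s,\lambda}}\,\E_I\one_{C_{s,\lambda}}\le1 .
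\]
By the definition of a core and Chebyshev's inequality, we have $\E_I\one_{C_{s,\lambda}}\ge g_{s,\lambda}-1/(4k)$ for all $s$ and $\lambda$, outside a set of measure at most $nL(8k\delta)^2\le n^{-15k}$. Outside this set every hit contributes at least $1/(4k)$ to the sum, so there are at most $4k$ hits.
\end{proof}

A set $S\subseteq U$ is \emph{$\kappa$-thin} if there are a $\kappa$-history and a typical step $t$ of its record such that the $t$-th report dominates $S$.

\begin{lemma}\label{lem:thin}
For every $\kappa\in[Z]$, the set $U$ is not a union of $k$ or fewer $\kappa$-thin sets.
\end{lemma}

\begin{proof}
Suppose that $\kappa$-thin sets $S^1,\dots,S^k$ cover $U$, with repetitions allowed. Take their histories and typical steps $t_1,\dots,t_k$. Fix $\lambda$ and let $I=\bigcup_iI^i_{t_i,\lambda}$, so that $|I|\le kM_\kappa\le M_{\kappa+1}<M$. By \eqref{eq:dom} and the definition of a core,
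\[
\big\|(\E_I\one_{S^i}-g^i_{t_i,\lambda})^+\big\|_1\le 3k/x_\lambda+2\delta\qquad\text{for each }i .
\]
We have $\sum_i\E_I\one_{S^i}\ge1$ everywhere, while $\sum_ig^i_{t_i,\lambda}<1/2$ outside $\bigcup_iA^i_{t_i,\lambda}$. By Markov's inequality,
\[
\mu\Big(U\setminus\bigcup_iA^i_{t_i,\lambda}\Big)\le2k\Big(\frac{3k}{x_\lambda}+2\delta\Big)\le\frac{10k^2}{x_\lambda}\le x_\lambda^{-1/2}.
\]
This holds for every $\lambda$, which contradicts Lemma~\ref{lem:walk}.
\end{proof}

Let $V_\kappa(S)$ be the least number of $\kappa$-thin sets whose union contains $S$ if this number is at most $k$, and let $V_\kappa(S)=k$ otherwise. Then $V_\kappa$ is a subadditive valuation. It is at most $1$ on $\kappa$-thin sets, and $V_\kappa(U)=k$ by Lemma~\ref{lem:thin}. Neither $u_\alpha$ nor $V_\kappa$ depends on the seller's policy.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each buyer is independently \emph{large} with probability $1/(kn)$, and then has valuation $V_\kappa$ for a uniform $\kappa\in[Z]$. Otherwise she is \emph{small}, and has valuation $u_\alpha$ for a uniform $\alpha\in[N]$. Giving everything to a large buyer, when there is one, shows that
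\[
\OPT\ge k(1-e^{-1/k})\ge3/4 .
\]

Fix an item pricing and a tie-breaking rule. As an experiment, run them against $n$ small buyers, and let $p^1,\dots,p^n$ be the posted prices. Independently draw a uniform $\kappa\in[Z]$. Call step $t$ \emph{open} if some set $S$ with $p^t(S)\le k$ is not $\kappa$-thin. We claim that the expected number of open steps is at most $3n/k$.

The label of buyer $t$ is independent of $p^t$ and of the earlier labels. So, except with probability at most $n(dr^d+n)/N=1/k$, the labels are distinct and Lemma~\ref{lem:small} applies at every step. In that case we choose, without looking at $\kappa$, one report per step as in the lemma. Their tags are distinct, and their bundles are disjoint because they were sold to different buyers.

By Lemma~\ref{lem:core}, all $nL$ indicator functions $\one_{C_{s,\lambda}}$ have $\kappa$-cores, except with probability at most $nL\delta^{-2}/Z=1/k$. When they do, we have a $\kappa$-history, and none of its typical steps is open. By Lemma~\ref{lem:typical}, at most $n/k$ steps are then open. This proves the claim.

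We now bound the welfare in the actual market, in three parts.
\begin{itemize}
\item The small buyers get total value at most $2\beta n=4/x_1\le1/k$.
\item The expected number of large buyers other than the first is at most $\binom n2(kn)^{-2}\le1/k^2$. They contribute at most $1/k$.
\item The first large buyer is buyer $t$ with probability at most $1/(kn)$. Given this event, the pair consisting of $p^t$ and her index $\kappa$ is distributed as in the experiment. Her bundle costs at most $k$, so its value is at most $1$ unless step $t$ is open, and at most $k$ in any case. She contributes at most $\frac1{kn}\big(n+k\cdot\frac{3n}k\big)=4/k$.
\end{itemize}
The expected welfare is therefore at most $6/k\le 8\,\OPT/k$.
\end{proof}

\subsection{Entry fees and menus}

In the market just built, an entry fee would keep the small buyers out. We prevent this by letting every buyer shop in many independent copies of the market. Her choice of tariff then says almost nothing about a typical copy.

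\begin{proof}[Proof of Theorem~\ref{thm:menu}]
Let $m_0$ be the number of items in the market of Theorem~\ref{thm:main}, and let $c=1/(m_0n^4k^4)$. Take $R$ disjoint copies of its items, so that $m=Rm_0$. Buyer $t$ draws an independent valuation $\theta_{t,\rho}$ from the distribution of that market for each copy $\rho\in[R]$, and adds her values across the copies. This valuation is subadditive, and $\OPT\ge3R/4$. A demanded bundle restricts to a demanded bundle in each copy.

Consider a menu pricing of size $Q\le2^{cm}$. By averaging, we may fix the coins of the seller and of the tie-breaking rule. The menu at step $t$ is then determined by the earlier valuations $\theta_{<t}$. The index $J_t\in[Q]$ of the chosen tariff is determined by $\theta_{\le t}$. The variables $\theta_{t,1},\dots,\theta_{t,R}$ are independent given $\theta_{<t}$, so the conditional mutual informations, measured in nats, satisfy
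\[
\sum_\rho I(\theta_{t,\rho};J_t\mid\theta_{<t})\le\ln Q\le\frac R{n^4k^4}.
\]
Let $\Delta_{t,\rho}$ be the expected total variation distance between the law of $(J_t,\theta_{t,\rho})$ given $\theta_{<t}$ and the product of its marginals. By the inequalities of Pinsker and Jensen, $\frac1R\sum_\rho\Delta_{t,\rho}\le1/(n^2k^2)$.

For each $\rho$ we define an item pricing for a single copy. The seller keeps an imagined history $\theta_{<t}$. He draws $J_t$ from its law given $\theta_{<t}$, and posts the prices that this tariff assigns to copy $\rho$. The arriving buyer supplies $\theta_{t,\rho}$. The remaining components of $\theta_t$ are then drawn from their law given $(\theta_{<t},J_t,\theta_{t,\rho})$, and ties are broken as the imagined buyer would break them. If the conditioning event has probability zero, ties are broken arbitrarily and all later prices are infinite.

Step by step, this process can be coupled with copy $\rho$ of the menu pricing, so that the two differ with probability at most $\sum_t\Delta_{t,\rho}$. The welfare in one copy never exceeds $nk$. By the proof of Theorem~\ref{thm:main}, the menu pricing has expected welfare at most $6/k+nk\sum_t\Delta_{t,\rho}$ in copy $\rho$. Summing over $\rho$ gives at most $7R/k\le10\,\OPT/k$.
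\end{proof}

The proof never uses that the buyer chooses her tariff selfishly. So the bound also holds if each buyer cooperatively sends the seller $cm$ bits before he sets her item prices.

\subsection{A nearly matching pricing}

We run a binary search on the prices of all items at once, around base prices that adjust as in a t\^atonnement. Items that sell even at the top of the search range turn out to be rare, and rationing takes care of them. The notation of this subsection is independent of the construction above.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Assume $\OPT>0$ and let $\Phi=\OPT/(21K)$. Suppose that every fixed price vector and every rationing has expected welfare less than $\Phi$. By Lemma~\ref{lem:fixed}, each $p\in\R_+^U$ has a set $T(p)$ with $p(T(p))\le\Phi$ and $\Util(p,T(p))\le\Phi$. We say that the items of $T(p)$ are \emph{sold} at $p$.

Let $(O_1,\dots,O_n)$ be the random optimal allocation, and let $f(S)=\sum_i\E[v_i(O_i\cap S)]$. Then $f$ is subadditive and $f(U)=\OPT$. Since the sets $O_i$ are disjoint,
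\begin{equation}\label{eq:unsold}
f(S)\le\Util(p,T(p))+p(S)\le\Phi+p(S)\qquad\text{whenever }S\cap T(p)=\emptyset .
\end{equation}

\emph{One round.} Let $a_0=0$, $a_1=2$, and $a_{\ell+1}=a_\ell^2$ for $\ell\ge1$. Let $\Lambda=a_{2^K-1}$. The choice of $K$ gives $\Lambda\ge10n$.

A round starts from base prices $z_j>0$ and makes $K$ tests. Each item keeps an interval, initially $[0,2^K]$. In a test, item $j$ has price $z_ja_\ell$, where $\ell$ is the midpoint of its interval. The item moves to the upper half of its interval if it is sold at the resulting price vector, and to the lower half otherwise. At the end its interval is $[\ell_j,\ell_j+1]$. Put
\[
y_j=a_{\ell_j},\qquad h_j=z_ja_{\ell_j+1}=z_j\max\{2,y_j^2\}.
\]
Call $j$ \emph{lost} if $y_j=\Lambda$. An item that is not lost was unsold at price $h_j$ in one of the tests. An item with $y_j>0$ was sold at price $z_jy_j$ in one of the tests. Hence
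\begin{equation}\label{eq:paid}
z_jy_j\le\Phi\quad\text{for all }j,\qquad\text{and}\qquad\sum_jz_jy_j\le K\Phi .
\end{equation}

\emph{Adjusting the base prices.} Start with $z_j=\Phi$ for all $j$, and perform $R$ rounds. After each round replace $z_j$ by
\[
z'_j=(1-1/\Lambda)z_j+z_jy_j/\Lambda=z_j\big(1+(y_j-1)/\Lambda\big).
\]
By \eqref{eq:paid}, $0<z_j\le\Phi$ throughout. Fix an item, drop its index, and let a bar denote the average over the rounds. We telescope three quantities.

First, telescoping $z$ gives
\begin{equation}\label{eq:z}
\overline z\le\overline{zy}+\Lambda\Phi/R .
\end{equation}

Second, $\sqrt{1+\xi}\ge1+0.4\,\xi$ on $[0,1]$, and $\sqrt{1+\xi}\ge1+\xi$ on $[-1,0]$. Hence $\sqrt{z'}-\sqrt z\ge\sqrt z\,(0.4y-1)/\Lambda$. The final base price is at most the initial one, so $\overline{y\sqrt z}\le2.5\,\overline{\sqrt z}$. Since $\sqrt h\le(1.5+y)\sqrt z$,
\begin{equation}\label{eq:sqrt}
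\Big(\overline{\sqrt h}\Big)^2\le16\Big(\overline{\sqrt z}\Big)^2\le16\,\overline z .
\end{equation}

Third, $\ln z$ rises by at least $\ln(3/2)$ when the item is lost, and falls by at most $2/\Lambda$ in any round. So the item is lost in at most a $5/\Lambda$ fraction of the rounds.

\emph{Covering the items.} Choose two rounds independently and uniformly, with outcomes $h$ and $h'$. Let $W$ be the set of items lost in either round. Then $\Pr[j\in W]\le10/\Lambda\le1/n$, and Lemma~\ref{lem:ration} gives $\E[f(W)]\le\sum_i\E[v_i(W)]\le2\Phi$.

Assign each item $j\notin W$ to one of the $2K$ tests in which it was unsold at price $\min\{h_j,h'_j\}$. This price is at most $\sqrt{h_jh'_j}$. By subadditivity and \eqref{eq:unsold},
\[
\OPT\le f(W)+2K\Phi+\sum_j\sqrt{h_jh_j'} .
\]
By independence and \eqref{eq:paid}--\eqref{eq:sqrt}, the last sum has expectation at most $16K\Phi+16m\Lambda\Phi/R$. Letting $R\to\infty$ gives $\OPT\le(18K+2)\Phi<21K\Phi$, a contradiction.
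\end{proof}

\section{Conclusion}

In the markets of Theorem~\ref{thm:main}, every Bayes--Nash equilibrium of the Dutch Walrasian mechanism with additive bids achieves half of the optimal welfare \cite{FFGL}. Adaptive bundle prices achieve a quarter \cite{KMRS}. Item prices achieve a vanishing fraction, however the seller revises them between arrivals. So for complement-free goods, letting strategic buyers bid on the items can be better, by an unbounded factor, than quoting the best item prices to buyers who take them as given.

The loss grows very slowly, and we have determined it as a function of the number of buyers up to a factor $O(\log\log\log\log n)$. Closing this gap is open. Our construction says much less about the dependence on the number of items, since it uses $m$ triply exponential in $n^{O(k)}$. The right rate for adaptive item prices in terms of $m$ is also open. Finally, our valuations are far from succinct, and it would be interesting to find natural classes between XOS and subadditive on which item prices still give a constant.

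\begin{thebibliography}{99}

\bibitem{AFKS} N.~Alon, E.~Fischer, M.~Krivelevich and M.~Szegedy. Efficient testing of large graphs. \emph{Combinatorica}, 20(4), 2000.

\bibitem{AHL} Y.~Anbalagan, H.~Huang, S.~Lovett, S.~Norin, A.~Vetta and H.~Wu. Large supports are required for well-supported Nash equilibria. arXiv:1504.03602, 2015.

\bibitem{AKS} S.~Assadi, T.~Kesselheim and S.~Singla. Improved truthful mechanisms for subadditive combinatorial auctions: Breaking the logarithmic barrier. In \emph{SODA}, 2021.

\bibitem{BLNP} M.~Babaioff, B.~Lucier, N.~Nisan and R.~Paes Leme. On the efficiency of the Walrasian mechanism. In \emph{EC}, 2014. arXiv:1311.0924.

\bibitem{BR} K.~Bhawalkar and T.~Roughgarden. Welfare guarantees for combinatorial auctions with item bidding. In \emph{SODA}, 2011.

\bibitem{CT} R.~Cole and Y.~Tao. Large market games with near optimal efficiency. In \emph{EC}, 2016. arXiv:1508.07370.

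\bibitem{CC} J.~Correa and A.~Cristi. A constant factor prophet inequality for online combinatorial auctions. In \emph{STOC}, 2023.

\bibitem{CZ} A.~Cristi and J.~Zhang. The optimal competitive ratio for subadditive online combinatorial auctions is less than 1/2. arXiv:2611.24920, 2026.

\bibitem{Dil} R.~P.~Dilworth. A decomposition theorem for partially ordered sets. \emph{Annals of Mathematics}, 51(1), 1950.

\bibitem{DNS} S.~Dobzinski, N.~Nisan and M.~Schapira. Approximation algorithms for combinatorial auctions with complement-free bidders. \emph{Mathematics of Operations Research}, 35(1), 2010.

\bibitem{DKL} P.~D\"utting, T.~Kesselheim and B.~Lucier. An $O(\log\log m)$ prophet inequality for subadditive combinatorial auctions. In \emph{FOCS}, 2020. arXiv:2004.09784.

\bibitem{DKT} P.~D\"utting, T.~Kesselheim and \'E.~Tardos. Algorithms as mechanisms: The price of anarchy of relax-and-round. In \emph{EC}, 2015. arXiv:1511.09208.

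\bibitem{EFRS} T.~Ezra, M.~Feldman, T.~Roughgarden and W.~Suksompong. Pricing multi-unit markets. arXiv:1705.06623, 2017.

\bibitem{Feige} U.~Feige. On maximizing welfare when utility functions are subadditive. \emph{SIAM Journal on Computing}, 39(1), 2009.

\bibitem{FFGL} M.~Feldman, H.~Fu, N.~Gravin and B.~Lucier. Simultaneous auctions are (almost) efficient. In \emph{STOC}, 2013.

\bibitem{FGL} M.~Feldman, N.~Gravin and B.~Lucier. Combinatorial auctions via posted prices. In \emph{SODA}, 2015. arXiv:1411.4916.

\bibitem{GS} F.~Gul and E.~Stacchetti. Walrasian equilibrium with gross substitutes. \emph{Journal of Economic Theory}, 87(1), 1999.

\bibitem{KC} A.~S.~Kelso and V.~P.~Crawford. Job matching, coalition formation, and gross substitutes. \emph{Econometrica}, 50(6), 1982.

\bibitem{KMRS} T.~Kroll, C.~MacRury, R.~Reiffenh\"auser and S.~M.~Sundaram. An efficient 1/4-competitive prophet inequality for subadditive combinatorial allocations. arXiv:2612.11643, 2026.

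\bibitem{MNP} C.~MacRury, R.~Neogi, K.~Pashkovich, S.~Singla, S.~M.~Sundaram and C.~Swamy. Efficient algorithms for online subadditive combinatorial allocations. arXiv:2610.09050, 2026.

\bibitem{OD} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{RS} A.~Rubinstein and S.~Singla. Improved combinatorial auctions with and without samples. arXiv:2610.17517, 2026.

\bibitem{Zhang} H.~Zhang. Improved prophet inequalities for combinatorial welfare maximization with (approximately) subadditive agents. In \emph{ESA}, 2020.

\end{thebibliography}

\end{document}
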